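# An exact formula for the general β Tracy–Widom laws and their spiked deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The top eigenvalues of β-ensembles with at most one near-critical spike have limit laws described by a random operator, a diffusion or a PDE. Formulas for these laws are known only at special values of β. We give one for every β > 0. It is a Mellin transform of a convergent series whose terms are finite-dimensional integrals of explicit functions. It covers the Tracy–Widom(β) law, its rank one deformations and the laws of all subsequent eigenvalues. The main step is to run the Riccati diffusion at complex β: we show that the laws extend holomorphically to Re β > 0, with polynomial growth on each half-plane Re β ≥ ε. They can therefore be recovered from the even values of β.

## 1. Introduction

Tracy and Widom (1994, 1996) computed the limiting largest eigenvalue distributions of the Gaussian ensembles with β = 1, 2, 4. Baik, Ben Arous and Péché (2005) found how the complex law deforms near the phase transition of Johnstone's (2001) spiked model. These computations rest on determinants and Pfaffians, which are not available at other values of β.

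Ramírez, Rider and Virág (2011) (hereafter RRV) constructed the Tracy–Widom(β) law for all β > 0 from the stochastic Airy operator. Bloemendal and Virág (2013, 2016) (hereafter BV I and BV II) brought in spikes through a boundary condition. They characterized the limits by a diffusion and by a parabolic PDE in which β is just a coefficient. Both papers close by turning to explicit solutions, at β = 2, 4 in the first and at β = 2 in the second.

Other formulas have been found one value of β at a time. Mo (2012) treated the real rank one case. Rumanov (2016) and Grava, Its, Kapaev and Mezzadri (2016) studied a Painlevé representation at β = 6. For even β, Desrosiers and Liu (2014) expressed the edge correlation functions through multivariate Airy integrals. At general β, Gorin and Shkolnikov (2018) and Gorin, Xu and Zhang (2024) wrote moments of exponential statistics as Brownian expectations. To our knowledge, no formula in terms of finite-dimensional integrals has been available for the Tracy–Widom(β) law at general β.

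Here we give such a formula, with or without a spike. We first fix notation.

For β > 0 and $w\in(-\infty,\infty]$, let $\Lambda_0\le\Lambda_1\le\cdots$ be the eigenvalues of
$$
-\frac{d^2}{dy^2}+y+\frac2{\sqrt\beta}\,b'_y\quad\text{on }L^2(\mathbb R_+),\qquad f'(0)=wf(0),
$$
where $b$ is a standard Brownian motion and $w=\infty$ means $f(0)=0$. Put
$$
F^k_\beta(x;w)=\mathbf P(-\Lambda_k\le x).
$$
Then $F^0_\beta(x;\infty)$ is the Tracy–Widom(β) distribution function. For β = 1, 2, 4 and finite $w$, these are the critical limit laws of rank one spiked Wishart matrices (BV I).

Write $\Delta$ for the Vandermonde product and
$$
G_\nu(\theta)=\int_{\mathbb R^\nu}|\Delta(\tau)|^{2\theta}e^{-|\tau|^2/2}\,d\tau=(2\pi)^{\nu/2}\prod_{i=1}^\nu\frac{\Gamma(1+i\theta)}{\Gamma(1+\theta)}
$$
for Mehta's integral. For a positive integer $j$, the *multivariate Bessel function* on $\mathbb C^\nu\times\mathbb C^\nu$ is the entire function
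$$
\mathcal B_j(z,s)={}_0F_0^{(j)}(z,s)=\sum_{\pi}\frac{C_\pi(z)\,C_\pi(s)}{|\pi|!\;C_\pi(1,\dots,1)}.
$$
The sum is over partitions with at most $\nu$ parts, and the $C_\pi$ are the Jack polynomials with parameter $\alpha=j$; see Forrester (2010), Chapter 13.

Given $\xi\in\mathbb R^n$, set $\nu=2jn$ and let $\hat\xi\in\mathbb R^\nu$ list each coordinate of $\xi$ exactly $2j$ times. With $z_a=1+i\tau_a$, define
$$
\mathcal A_{j,n}(\xi;w)=\frac1{G_\nu(1/j)}\int_{\mathbb R^\nu}\prod_{a=1}^\nu(z_a+w)\,e^{z_a^3/3}\;\mathcal B_j(-z,\hat\xi)\,|\Delta(\tau)|^{2/j}\,d\tau .
\tag{1.1}
$$
When $w=\infty$, the factors $z_a+w$ are omitted. Next let
$$
R_{j,n}(\xi;\infty)=\Big(\frac{j!}{2\pi j^j}\Big)^n\Delta(\xi)^{2j}\,\mathcal A_{j,n}(\xi;\infty)
\tag{1.2}
$$
and, for real $w$, with $T=u_1+\dots+u_n$,
$$
R_{j,n}(\xi;w)=\Big(\frac{j}{2\pi}\Big)^n\Delta(\xi)^{2j}\int_{\mathbb R_+^n}\prod_{i=1}^n u_i^{j-1}e^{ju_i\xi_i}\;e^{j(w^3-(w+T)^3)/3}\,\mathcal A_{j,n}(\xi;w+T)\,du .
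\tag{1.3}
$$
Finally, put
$$
S_j^k(x;w)=1+\sum_{n>k}\frac{(-1)^{n-k}}{n!}\binom{n-1}{k}\int_{(x,\infty)^n}R_{j,n}(\xi;w)\,d\xi .
\tag{1.4}
$$
For $j=1$, $k=0$ and $w=\infty$, this is the Fredholm expansion of the Airy kernel determinant.

**Theorem 1.1.** *Let $x\in\mathbb R$, $w\in(-\infty,\infty]$ and $k\ge0$. For every positive integer $j$ we have $F^k_{2j}(x;w)=S^k_j(x;w)$. For every other $\beta>0$,*
$$
\boxed{\;F_\beta^k(x;w)=\frac1{\Gamma(-\beta/2)}\int_0^\infty\Bigg(\sum_{j>\beta/2}\frac{(-t)^j}{j!}\,S_j^k(x;w)\Bigg)\frac{dt}{t^{1+\beta/2}}\;}
\tag{1.5}
$$
*where $j$ runs over integers. Each sum and integral in (1.1)–(1.5), taken in the order written, converges absolutely.*

Formula (1.5) has the shape of Ramanujan's master theorem; see Hardy (1940), Chapter XI. That theorem applies to functions that are holomorphic in a half-plane and do not grow too fast there. Our main task is to establish this property in the variable β.

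**Theorem 1.2.** *The function $\beta\mapsto F^k_\beta(x;w)$ extends holomorphically to $\operatorname{Re}\beta>0$. For each $\varepsilon>0$ and each bounded set of $x$ there is a constant $C$ such that*
$$
|F^k_\beta(x;w)|\le C(k+1)(1+|\beta|)^C
\tag{1.6}
$$
*for all $\operatorname{Re}\beta\ge\varepsilon$, all $w\in(-\infty,\infty]$ and all $k\ge0$.*

For an $N\times N$ ensemble, holomorphy is clear from the joint density. The bound obtained by taking absolute values deteriorates exponentially in $N$, however, and says nothing about the limit. We work directly with the limiting diffusion.

Two recent papers on the bulk process Sine$_\beta$ are closest in method. Li, Qu, Valkó and Virág (2026) continue its pair correlation to Re β > 0 using energy estimates with a complex diffusion coefficient. Assiotis (2026) extends an identity from even β to a range of real β by proving holomorphy and polynomial growth. We use both ideas.

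The edge presents an additional difficulty. In the bulk, the drift of the phase is a rotation and costs nothing in an energy estimate. At the edge the drift has hyperbolic fixed points and acts for an infinite time. The usual $L^2$ and $H^1$ estimates then lose a factor $\exp(cL^{3/2})$ by time $L$. Section 3 removes this loss by measuring the solution differently near the two kinds of fixed point.

Section 2 sets up the equation at complex β, and Section 3 proves Theorem 1.2. Section 4 evaluates the laws at even β. Without a spike, the correlation functions (1.2) are those of Desrosiers and Liu (2014); we include a short derivation that also gives (1.3). Section 5 deduces (1.5).

The result has two limitations. Formula (1.5) is exact but involves heavy cancellation, and we do not propose it as a numerical method. Also, we treat at most one spike. The rank $r$ diffusion of BV II has a singular repulsion term that our energy estimate does not handle, and we do not prove Theorem 1.2 for $r\ge2$.

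## 2. The diffusion at complex temperature

In this section we rewrite the Riccati diffusion in an angle variable, where its coefficients are smooth. We then solve its backward equation on bounded time intervals for complex β.

### 2.1. The angle variable

Let $p$ solve
$$
dp=\frac2{\sqrt\beta}\,db+(y-p^2)\,dy,\qquad p(x)=w,
$$
with a restart at $+\infty$ after each explosion to $-\infty$. Let $K$ be the number of explosions. We use the following from RRV, Section 3, and BV I, Section 4. It is the rank one case of Theorem 1.5 and Lemma 5.5 in BV II.

**Fact 2.1.** *For every $\beta>0$ we have $F^k_\beta(x;w)=\mathbf P(K\le k)$. Almost surely, $K<\infty$ and $p(y)/\sqrt y\to1$ as $y\to\infty$.*

Fix a smooth function $a\ge1$ with $a(y)=1$ for $y\le0$ and $a(y)=\sqrt y$ for $y\ge2$. Write $p=a(y)\cot\Phi_y$, where $\Phi$ is continuous and starts in $[0,\pi)$. Explosions correspond to upward crossings of multiples of $\pi$. By Fact 2.1,
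$$
\Phi_y\to K\pi+\pi/4\qquad\text{a.s.}
\tag{2.1}
$$

Put
$$
\kappa=2/\beta,\qquad \sigma(\varphi)=\sin^2\varphi,\qquad X=\sigma\,\partial_\varphi .
$$
Since $\partial_p=-a^{-1}X$, the process $\Phi$ is the diffusion on $\mathbb R$ with generator
$$
\mathcal L_y=\frac\kappa{a^2}X^2+h\,\partial_\varphi,\qquad
h=a\cos^2\varphi-\frac ya\sin^2\varphi+\frac1{2a}\frac{da}{dy}\sin2\varphi .
\tag{2.2}
$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals 1 on $|\varphi-\pi/4|\le7\pi/16$ and is supported in $|\varphi-\pi/4|<\pi/2$. For real β and $y\le L$, define
$$
u_L(y,\varphi)=\mathbf E\big[\chi(\Phi_L)\mid\Phi_y=\varphi\big].
\tag{2.3}
$$
Let $\varphi_0\in[0,\pi)$ be the angle corresponding to $w$ at time $x$. The coefficients in (2.2) are $\pi$-periodic, so (2.1) gives
$$
u_L(x,\varphi_0-k\pi)\longrightarrow\mathbf P(K=k)\qquad\text{as }L\to\infty .
\tag{2.4}
$$

### 2.2. The backward equation

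We now allow complex β with $\operatorname{Re}\beta>0$. Write $\kappa_1=\operatorname{Re}\kappa>0$ and note that
$$
|\kappa|^2/\kappa_1=2/\operatorname{Re}\beta .
\tag{2.5}
$$
Let $H^n$ denote the Sobolev spaces on $\mathbb R$ in the variable $\varphi$.

**Lemma 2.2.** *The function $u_L$ extends holomorphically to $\operatorname{Re}\beta>0$. The extension belongs to $C^1([x,L];H^n)$ for every $n$ and solves*
$$
\partial_yu+\mathcal L_yu=0,\qquad u(L,\cdot)=\chi .
\tag{2.6}
$$

*Proof.* If $V$ is a smooth, real, periodic vector field, then $V+V^*$ is bounded on $H^n$, the adjoint being taken in $H^n$. In that space,
$$
2\operatorname{Re}\kappa\langle X^2f,f\rangle=-2\kappa_1\|Xf\|^2+2\operatorname{Re}\kappa\langle Xf,(X+X^*)f\rangle\le\frac{|\kappa|^2}{2\kappa_1}\|X+X^*\|^2\|f\|^2 .
$$
The drift term contributes at most a constant times $\|f\|^2$ on $[x,L]$.

Let $\Pi$ be the Fourier cutoff to a large interval. It is an orthogonal projection in every $H^n$. Replace each vector field $V$ in (2.6) by $\Pi V\Pi$. The result is a linear ODE with bounded coefficients, and its solution is entire in $\kappa$. The bounds above still apply. Hence these solutions and their $y$-derivatives are bounded in every $H^n$, uniformly in the cutoff and locally uniformly in $\operatorname{Re}\kappa>0$.

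By the Arzelà–Ascoli and Montel theorems, a subsequence converges locally uniformly, together with all $\varphi$-derivatives. The limit is holomorphic in $\kappa$, is bounded in every $H^n$ and solves (2.6). The equation then gives the stated regularity in $y$. For real β, Itô's formula identifies the limit with (2.3). ∎

## 3. Bounds uniform in time

The goal of this section is the following estimate.

**Proposition 3.1.** *For each $\varepsilon>0$ and each bounded set of $x$ there is a constant $C$ such that*
$$
\sup_{L\ge x}\ \sup_\varphi|u_L(x,\varphi)|\le C(1+|\beta|)^C\qquad\text{for }\operatorname{Re}\beta\ge\varepsilon .
$$

Put $M=2/\varepsilon$. By (2.5),
$$
|\kappa|^2\le M\kappa_1,\qquad\text{and hence}\qquad\kappa_1\le|\kappa|\le M .
\tag{3.1}
$$
Throughout the section, constants $C$ depend only on $M$ and the bounded set of $x$. Primes denote $\varphi$-derivatives and $\|\cdot\|$ is the $L^2(\mathbb R)$ norm. We write $u=u_L$ and $v=u'$. With $\tilde Xf=(\sigma f)'$ we have $(X^2u)'=\tilde X^2v$, so
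$$
-\partial_yv=\kappa a^{-2}\tilde X^2v+(hv)' .
$$

### 3.1. Weighted inequalities

Let $m$ be a positive, periodic, Lipschitz weight, and put $\ell=1+|m'|/m$. For smooth, real, periodic $g$ and $f\in H^2$, integration by parts gives
$$
2\operatorname{Re}\int gf'\bar f\,m=-\int(gm)'|f|^2,\qquad
2\operatorname{Re}\int(gf)'\bar f\,m=\int(g'm-gm')|f|^2 .
\tag{3.2}
$$

**Lemma 3.2.** *For $D=X$ or $D=\tilde X$,*
$$
2\operatorname{Re}\,\kappa\int(D^2f)\bar f\,m\le-\kappa_1\int|Df|^2m+M\int\ell^2|f|^2m .
$$

*Proof.* We have
$$
\int(D^2f)\bar f\,m=-\int|Df|^2m-\int(Df)\bar f\,(\sigma m'\pm\sigma'm),
$$
with the plus sign for $X$. Also $|\sigma m'\pm\sigma'm|\le\ell m$. Now use $2|\kappa|AB\le\kappa_1A^2+MB^2$, which follows from (3.1). ∎

Take $m=1$ and note that $|h'|\le C(1+y_+)^{1/2}$ for $y\ge x$. Gronwall's lemma gives the crude bound
$$
\|u(x)\|_{H^1}\le\exp\big(C(1+y_+^{3/2})\big)\,\|u(y)\|_{H^1},\qquad x\le y\le L .
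\tag{3.3}
$$
We will use it only for $y^{3/2}$ of order at most $\log(2+|\beta|)$.

### 3.2. Plateaus and the weight

For $y\ge2$ put $s=y^{3/2}$. Let a dot denote $-y^{-1/2}\partial_y=-\frac32\partial_s$, a derivative in backward time. Equation (2.6) becomes
$$
\dot u=\mathcal Mu,\qquad
\mathcal M=c\,\partial_\varphi+\frac1s\Big(\kappa X^2+\tfrac14\sin2\varphi\,\partial_\varphi\Big),\qquad c=\cos2\varphi .
\tag{3.4}
$$
Let $d=d(\varphi)\in[0,\pi/2]$ be the distance from $\varphi$ to $\pi/4+\pi\mathbb Z$. Then, almost everywhere,
$$
c'=-2\cos2d,\qquad c\,d'=-\sin2d .
$$

The transport term in (3.4) flattens $u$ into plateaus around $d=0$ and steepens it into jumps at $d=\pi/2$. It therefore contracts the $L^2$ norm of $v$ on the plateaus and the $L^2$ norm of $u$ at the jumps. We combine these two contractions and keep track of the plateau heights separately.

Let
$$
J=\{d\le3\pi/8\},\qquad I=\{d\ge7\pi/16\},
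$$
and let $J_i$ be the component of $J$ containing $\pi/4+i\pi$. Fix a smooth probability density $\eta$ supported in $J_0$. Write $\eta_i$ and $\chi_i$ for the translates of $\eta$ and $\chi$ by $i\pi$. The $\chi_i$ have disjoint supports, $\chi_i=1$ on $J_i$, and $\chi_i'$ is supported in $I$. Define
$$
u_i=\int\eta_iu,\qquad U=\Big(\sum_{i\in\mathbb Z}|u_i|^2\Big)^{1/2},\qquad\tilde u=u-\sum_{i\in\mathbb Z}u_i\chi_i .
$$

Let $\psi$ equal 1 for $d\le\pi/8$, equal 0 on $I$, and be linear in $d$ in between. Then $\psi\ge1/5$ on $J$. Set
$$
Q=\frac{Ms^4}{\kappa_1}\ge s^4,\qquad m=Q^{10\psi-1},\qquad\gamma=10\log Q .
$$
The weight satisfies
$$
m\ge Q\ \text{ on }J,\qquad m=Q^{-1}\ \text{ on }I,\qquad m\ge Q^{-1}\ \text{ and }\ |\dot m|\le\frac{54}s\,m\ \text{ everywhere.}
\tag{3.5}
$$
It is locally constant in $\varphi$ outside the *slopes* $\{\pi/8\le d\le7\pi/16\}$. On the slopes, $|\psi'|=16/(5\pi)$ and $\sin2d\ge\sin(\pi/8)$, so
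$$
|m'|/m\le2\gamma,\qquad c\,m'/m\ge\gamma/3 .
\tag{3.6}
$$

We work in the range
$$
s\ge s_0:=C_0\big(1+\log(M/\kappa_1)\big),
\tag{3.7}
$$
where $C_0$ is a large constant. By choosing $C_0$, we can make $s$, $\gamma$ and $s/\gamma$ exceed any given constant throughout this range, uniformly in β. The constants $C$ in the next subsection do not depend on $C_0$.

### 3.3. The energy estimate

Define
$$
E_0=\|\tilde u\|^2,\qquad E_1=\int|v|^2m,\qquad E=E_0+E_1 .
$$

**Lemma 3.3.** *If $C_0$ is large enough, then for $s_0\le s\le L^{3/2}$,*
$$
\dot E\le-\tfrac12E+CU^2,\qquad\Big(\sum_i|\dot u_i|^2\Big)^{1/2}\le Cs^{-2}E^{1/2}.
\tag{3.8}
$$

*Proof.* We begin with the plateau heights. By (3.4),
$$
\dot u=cv+s^{-1}\big(\kappa\sigma(\sigma v)'+\tfrac14v\sin2\varphi\big).
$$
Integrate against $\eta_i$ and move the remaining derivative onto $\eta_i\sigma$. This gives $|\dot u_i|^2\le C\int_{J_i}|v|^2$. By (3.5),
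$$
\sum_i|\dot u_i|^2\le CE_1/Q ,
\tag{3.9}
$$
which implies the second inequality in (3.8).

Next consider $E_1$. Differentiate (3.4) in $\varphi$ and apply (3.2), Lemma 3.2 and (3.5):
$$
\dot E_1\le\int|v|^2m\Big[-2\cos2d-\frac{cm'}m+\frac Cs\ell^2\Big].
$$
We bound the bracket in three regions.

- Where $d<\pi/8$, it is at most $-\sqrt2+C/s\le-1$.
- On the slopes, (3.6) bounds it by $2-\gamma/3+C\gamma^2/s\le-1$.
- On $I$, it is at most 3.

Since $m=Q^{-1}$ on $I$, we get $\dot E_1\le-E_1+4Q^{-1}\int_I|v|^2$. On $I$ the function $\sigma$ is bounded away from zero, and $v=\tilde u'+\sum_iu_i\chi_i'$. Therefore
$$
\dot E_1\le-E_1+\frac CQ\|X\tilde u\|^2+CU^2 .
\tag{3.10}
$$

Finally consider $E_0$. We have
$$
\dot{\tilde u}=\mathcal M\tilde u+g,\qquad g=\sum_iu_i\,\mathcal M\chi_i-\sum_i\dot u_i\chi_i ,
$$
and $\|g\|^2\le CU^2+CE_1/Q$ by (3.1) and (3.9). Apply (3.2) and Lemma 3.2 with weight 1:
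$$
\dot E_0\le\int\Big(2\cos2d+\frac Cs\Big)|\tilde u|^2-\frac{\kappa_1}s\|X\tilde u\|^2+\tfrac15E_0+5\|g\|^2 .
$$
Off $J$ we have $2\cos2d\le-\sqrt2$. On $J_i$ we have $\tilde u=u-u_i$, so Poincaré's inequality gives
$$
\int_J|\tilde u|^2\le C\int_J|v|^2\le CE_1/Q .
$$
It follows that
$$
\dot E_0\le-E_0-\frac{\kappa_1}s\|X\tilde u\|^2+\frac CQE_1+CU^2 .
\tag{3.11}
$$

Now add (3.10) and (3.11). For large $s$, the quantity $C/Q=C\kappa_1/(Ms^4)$ is smaller than both $\kappa_1/s$ and $1/2$. This proves the first inequality in (3.8). ∎

### 3.4. Proof of the growth bound

*Proof of Proposition 3.1.* Put $y_0=s_0^{2/3}$, and take $C_0$ large enough that $y_0>\max(x,2)$.

Suppose first that $L>y_0$. At time $L$ we have $u=\chi$. Thus $U=1$ and $E_0=0$, and $E_1\le C$ because $\chi'$ is supported in $I$. Let $U_*$ be the maximum of $U$ on $[y_0,L]$, which is finite by Lemma 2.2. The first inequality in (3.8) gives $E\le C(1+U_*^2)$ on this interval. Integrating the second then gives
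$$
U_*\le1+Cs_0^{-1}(1+U_*).
$$
For large $C_0$ it follows that $U_*\le2$ and $E\le C$. We now fix $C_0$. Since $m\ge Q^{-1}$,
$$
\|u(y_0)\|_{H^1}^2\le CMs_0^4/\kappa_1 .
$$
Combining this with (3.3), (3.7) and the Sobolev inequality yields
$$
\sup_\varphi|u_L(x,\varphi)|\le C(M/\kappa_1)^C .
$$
If $L\le y_0$, the same bound follows from (3.3) alone. To finish, note that $M/\kappa_1\le M^2|\beta|^2/4$ by (3.1). ∎

*Proof of Theorem 1.2.* The functions $\beta\mapsto u_L(x,\varphi_0-i\pi)$ are holomorphic on $\operatorname{Re}\beta>0$. By Proposition 3.1 they are locally bounded there, uniformly in $L$. By (2.4) they converge to $\mathbf P(K=i)$ on the positive axis. Vitali's theorem gives a holomorphic limit on the half-plane, and the limit inherits the bound of Proposition 3.1. Sum over $0\le i\le k$ and use Fact 2.1. ∎

## 4. The laws at even β

In this section $\beta=2j$, where $j$ is a positive integer. The correlation functions of a finite ensemble are then polynomial moments of a characteristic polynomial. A duality turns these moments into integrals whose dimension does not depend on the matrix size.

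### 4.1. The finite ensemble

Let $H$ be the $N\times N$ symmetric tridiagonal matrix of Dumitriu and Edelman (2002), with $\mu\in\mathbb R$ added to its first diagonal entry. Before this addition, its independent entries are $N(0,2/\beta)$ on the diagonal and $\chi_{(N-1)\beta}/\sqrt\beta,\dots,\chi_\beta/\sqrt\beta$ next to it.

When $\mu=0$, we have $H_{11}=\sum q_i\lambda_i$, where $q$ is Dirichlet$(j,\dots,j)$ and independent of the eigenvalues. Shifting the mean of $H_{11}$ shows that the unordered eigenvalues have density
$$
\frac1{Z_N}\Delta(\lambda)^{2j}e^{-j|\lambda|^2/2}\;\mathbf E_q\,e^{j\mu\sum q_i\lambda_i-j\mu^2/2},\qquad Z_N=j^{-N/2-jN(N-1)/2}G_N(j).
\tag{4.1}
$$
This is the Gaussian β-ensemble with external source $(\mu,0,\dots,0)$. We need three known results.

**Fact 4.1** (RRV; BV I). *If $N^{1/3}(1-\mu/\sqrt N)\to w\in(-\infty,\infty]$, then the numbers $N^{1/6}(\lambda_i-2\sqrt N)$, in decreasing order, converge to $-\Lambda_0,-\Lambda_1,\dots$ in finite-dimensional distributions.*

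**Fact 4.2** (Forrester 2010, Chapter 13; Rösler 1999). *The function $\mathcal B_j$ is symmetric in its two arguments. For $\zeta\in\mathbb C$,*
$$
\mathcal B_j(\zeta z,s)=\mathcal B_j(z,\zeta s),\qquad\mathcal B_j(z+\zeta\mathbf 1,s)=e^{\zeta\sum s_a}\mathcal B_j(z,s).
$$
*For real $\tau$ and $s$ we have $|\mathcal B_j(i\tau,s)|\le1$.*

**Fact 4.3** (Desrosiers 2009). *For $s\in\mathbb R^\nu$, the average $D_{N,\mu}(s)=\mathbf E\prod_a\det(s_a-H)$ equals*
$$
\frac{e^{|s|^2/2}}{G_\nu(1/j)}\int_{\mathbb R^\nu}\prod_a\omega_a^{N-1}(\omega_a-\mu)\,e^{\omega_a^2/2}\;\mathcal B_j(-\omega,s)\,|\Delta(\tau)|^{2/j}\,d\tau,\qquad\omega=i\tau .
\tag{4.2}
$$

In (4.2) we may take $\omega=\zeta\mathbf 1+i\tau$ for any $\zeta\in\mathbb C$. Indeed, the integral is entire in $\zeta$ by Fact 4.2, and it is constant for imaginary $\zeta$ because $\Delta$ is translation invariant. Fact 4.2 also shows that (1.1) and (1.3) converge absolutely, since $|e^{z_a^3/3}|=e^{1/3-\tau_a^2}$.

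Fix $n$ and put $N'=N-n$ and $\nu=2jn$. Given $q_1,\dots,q_n$, the remaining weights form a Dirichlet vector multiplied by $1-\bar q$, where $\bar q=q_1+\dots+q_n$. Integrating out $N'$ eigenvalues in (4.1) therefore gives the $n$-point correlation function
$$
\rho^N_n(\lambda)=\frac{N!}{N'!}\frac{Z_{N'}}{Z_N}\,\Delta(\lambda)^{2j}e^{-j|\lambda|^2/2}\;\mathbf E_q\Big[e^{j\mu\sum_{i\le n}q_i\lambda_i+j(\mu'^2-\mu^2)/2}\,D_{N',\mu'}(\hat\lambda)\Big].
\tag{4.3}
$$
Here $\lambda\in\mathbb R^n$ and $\mu'=(1-\bar q)\mu$.

### 4.2. The edge limit

Put $\delta=N^{-1/3}$ and $\lambda_i=\sqrt N(2+\delta^2\xi_i)$. Take $\mu=\sqrt N(1-\delta w)$ for real $w$, and $\mu=0$ for $w=\infty$.

**Proposition 4.4.** *As $N\to\infty$, we have $N^{-n/6}\rho_n^N(\lambda)\to R_{j,n}(\xi;w)$, boundedly on compact sets of $\xi$.*

*Proof.* First let $\mu=0$, so that the expectation in (4.3) is $D_{N',0}(\hat\lambda)$. In (4.2), shift the contour and rescale so that $\omega_a=\sqrt N(1+\delta z_a)$ with $z_a=1+i\tau_a$. By Fact 4.2,
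$$
e^{-j|\lambda|^2/2}D_{N',0}(\hat\lambda)=(1+o(1))\,\frac{N^{jnN'+(\nu+\nu(\nu-1)/j)/6}\,e^{-jnN}}{G_\nu(1/j)}\int\prod_af_N(z_a)\;\mathcal B_j(-z,\hat\xi)\,|\Delta(\tau)|^{2/j}d\tau,
$$
where
$$
f_N(z)=(1+\delta z)^{N'}\exp\Big(-\frac z{\delta^2}+\frac{z^2}{2\delta}\Big)\longrightarrow e^{z^3/3}.
$$
For domination, use $N'\le N=\delta^{-3}$ and
$$
0\le\log|1+\delta z|\le\log(1+\delta)+\frac{\delta^2\tau^2}{2(1+\delta)^2}.
$$
These give $|f_N(1+i\tau)|\le e^{1/3-3\tau^2/8}$. Also $|\mathcal B_j(-z,\hat\xi)|\le e^{-2j\sum\xi_i}$. Hence the integral divided by $G_\nu(1/j)$ converges to $\mathcal A_{j,n}(\xi;\infty)$, boundedly on compact sets.

Stirling's formula gives
$$
\frac{N!}{N'!}\frac{Z_{N'}}{Z_N}\sim\Big(\frac{j!}{2\pi j^j}\Big)^nN^{n/2-jnN+jn(n-1)/2}\,e^{jnN}.
$$
The Jacobian and the factor $\Delta(\lambda)^{2j}$ contribute $N^{-n/6-jn(n-1)/6}\Delta(\xi)^{2j}$. All powers of $N$ and of $e$ cancel, and we obtain (1.2).

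Now let $w$ be real. Write $q_i=\delta u_i$ and $T=u_1+\dots+u_n$. The density of $u$, supported on $\{\delta T<1\}$, is
$$
\delta^{nj}\,\frac{\Gamma(Nj)}{\Gamma(j)^n\Gamma(N'j)}\prod_iu_i^{j-1}\,(1-\delta T)^{N'j-1}.
$$
Compared with the case $\mu=0$, the integrand of (4.2) gains the factors
$$
1-\frac{\mu'}{\omega_a}=\delta\,\frac{z_a+w+T-\delta wT}{1+\delta z_a},\qquad a=1,\dots,\nu ,
$$
and $|1+\delta z_a|\ge1$. The new constants combine to
$$
\delta^{nj+\nu}\,\frac{\Gamma(Nj)}{\Gamma(j)^n\Gamma(N'j)}\longrightarrow\Big(\frac{j^j}{(j-1)!}\Big)^n .
$$

It remains to handle the product of $(1-\delta T)^{N'j-1}$ and the exponential inside the expectation in (4.3). Expand $\log(1-\delta T)$ to third order, noting that the remainder is negative. The logarithm of the product, divided by $j$, is then at most
$$
-w^2T-wT^2-\tfrac13T^3+\tfrac12\delta w^2T^2+(1-\delta w)\sum_iu_i\xi_i+O(1),
$$
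uniformly in $u$. For fixed $u$ it converges to
$$
\tfrac13\big(w^3-(w+T)^3\big)+\sum_iu_i\xi_i .
$$
Dominated convergence gives (1.3). ∎

To sum over $n$, we need a tail bound for the number of explosions.

**Lemma 4.5.** *For all $\beta>0$, $x$ and $w$, we have $\mathbf E\,3^K<\infty$.*

*Proof.* Choose $y_1>x$ with $F_\beta^0(y_1;\infty)\ge19/20$. Let $K_1$ and $K_2$ count the explosions up to and after time $y_1$.

The coefficients of $\Phi$ are bounded on $[x,y_1]$, so $K_1\le\Phi_{y_1}/\pi$ has a Gaussian tail. After an explosion at a time $y>y_1$, another one occurs with probability $1-F^0_\beta(y;\infty)\le1/20$. Hence $\mathbf P(K_2>i)\le20^{-i}$. Both $\mathbf E\,9^{K_1}$ and $\mathbf E\,9^{K_2}$ are therefore finite, and Cauchy–Schwarz finishes the proof. ∎

**Proposition 4.6.** *We have $F^k_{2j}(x;w)=S^k_j(x;w)$, and the series (1.4) converges absolutely.*

*Proof.* Take a bounded interval whose endpoints almost surely avoid the points $-\Lambda_i$. By Fact 4.1, the number of rescaled eigenvalues in it converges in law. By Proposition 4.4, all factorial moments of this number are bounded in $N$. They therefore converge to those of the limit, and the $n$th one is the integral of $R_{j,n}$ over the $n$th power of the interval.

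Let the interval increase to $(x,\infty)$. By Fact 2.1, the number of points $-\Lambda_i$ in $(x,\infty)$ has the law of $K$. Monotone convergence gives
$$
\mathbf E\binom Kn=\frac1{n!}\int_{(x,\infty)^n}R_{j,n}(\xi;w)\,d\xi .
$$
Now take expectations in the inclusion–exclusion identity
$$
\mathbf 1_{\{K\le k\}}=1+\sum_{n>k}(-1)^{n-k}\binom{n-1}k\binom Kn .
$$
The absolute values of the terms sum to at most $3^K$, so Lemma 4.5 justifies exchanging sum and expectation. ∎

**Remark 4.7.** The case $j=n=1$ gives a check on the constants. With $f=(w-\partial_\xi)\operatorname{Ai}$, formula (1.1) reduces to $\mathcal A_{1,1}(\xi;w)=2\pi(f'^2-ff'')$. Then (1.3) evaluates to
$$
R_{1,1}(\xi;w)=\operatorname{Ai}'(\xi)^2-\xi\operatorname{Ai}(\xi)^2+\operatorname{Ai}(\xi)\,g(\xi),
$$
where $g'+wg=\operatorname{Ai}$. For $w>0$ we have $g(\xi)=\int_0^\infty e^{-wu}\operatorname{Ai}(\xi-u)\,du$. This is the diagonal of the rank one kernel of Baik, Ben Arous and Péché (2005).

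## 5. From even β to all β

*Proof of Theorem 1.1.* The even case is Proposition 4.6. For the other values, fix $x$, $w$ and $k$, and write
$$
f(\theta)=F^k_{2\theta}(x;w),\qquad\operatorname{Re}\theta>0 .
$$
Fix an integer $l\ge0$. For $l<c<l+1$ and $t>0$, define
$$
\Psi(t)=\frac1{2\pi i}\int_{c-i\infty}^{c+i\infty}\Gamma(-\theta)f(\theta)\,t^\theta\,d\theta .
\tag{5.1}
$$
The Gamma factor decays exponentially on vertical lines, while $f$ grows polynomially by Theorem 1.2. So the integral converges and does not depend on $c$. In particular,
$$
|\Psi(t)|\le C_c\,t^c\qquad\text{for every }c\in(l,l+1).
\tag{5.2}
$$

Move the contour to $\operatorname{Re}\theta=n+\frac12$, where $n>l$ is an integer. On this line, the functional equation of the Gamma function gives
$$
|\Gamma(-\theta)|\le\frac{C\,e^{-\pi|\operatorname{Im}\theta|/2}}{\Gamma(n+3/2)} .
$$
By (1.6), the integral over the new contour tends to zero as $n\to\infty$. The residue of $\Gamma(-\theta)$ at $\theta=j$ is $-(-1)^j/j!$, and the poles are encircled clockwise. Therefore
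$$
\Psi(t)=\sum_{j>l}\frac{(-t)^j}{j!}f(j)=\sum_{j>l}\frac{(-t)^j}{j!}S^k_j(x;w).
$$
This series converges absolutely because $0\le f(j)\le1$.

Now let $l<\theta<l+1$. By (5.2), used with one $c$ on each side of $\theta$, the function $t^{-\theta-1}\Psi(t)$ is integrable on $(0,\infty)$. Fourier inversion of (5.1) in the variable $\log t$ gives
$$
\int_0^\infty\Psi(t)\,t^{-\theta-1}\,dt=\Gamma(-\theta)f(\theta).
$$
With $\theta=\beta/2$, this is (1.5). ∎
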